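# Generic rigidity in dimension four and rank-three matrix completion are universal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the row matroid of any matrix of affine linear forms with integer coefficients is a minor of the generic rigidity matroid in dimension 4, and of the rank-3 matrix completion matroid, on a graph of polynomial size. For each fixed $d\ge4$, deciding generic rigidity in $\mathbb R^d$ is polynomial-time equivalent to symbolic determinant identity testing. No finite list of circuits characterizes these rigidity matroids by maximality. We also disprove a conjecture of Brakensiek, Dhar, Gao, Gopi and Larson, and determine the numbers of parity checks for which the erasure patterns of maximally recoverable tensor codes depend on the characteristic.

## 1. Introduction

Let $\mathcal R_d$ be the generic $d$-dimensional rigidity matroid on the edges of a complete graph. For a prime field $\mathbb F$, let $\mathcal B_{\mathbb F}(a,b)$ be the generic bipartite rigidity matroid of [KNN], defined in §2.

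The matroid $\mathcal B_{\mathbb Q}(d,d)$ records which entries of a generic rank-$d$ matrix are algebraically independent. The independent sets of $\mathcal B_{\mathbb F}(a,b)$ are the erasure patterns corrected by a *maximally recoverable* tensor product of codes with $a$ and $b$ parity checks [BDGGL].

A *symbolic matrix* is $M=M_0+x_1M_1+\dots+x_nM_n$, where the $M_i$ are integer matrices. *Edmonds' problem* over $\mathbb F$, also called symbolic determinant identity testing, asks whether a square symbolic matrix is nonsingular over $\mathbb F(x_1,\dots,x_n)$. It has an easy randomized algorithm. Finding a deterministic polynomial-time algorithm is a central open problem.

### Previous results

**Rigidity.** For $d\le2$, the Pollaczek-Geiringer–Laman theorem [La] leads to a polynomial-time algorithm. For $d\ge3$, a good characterization is a long-standing open problem; see [JJV]. Clinch, Jackson and Tanigawa [CJT] found one for the cofactor matroid, which conjecturally equals $\mathcal R_3$. Rigidity has been studied as a special case of Edmonds' problem [RW]. I know of no earlier reduction in the other direction.

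Jackson and Tanigawa [JT] conjectured that, for $d\ge 3$, $\mathcal R_d$ is the unique maximal matroid in which all copies of $K_{d+2}$ and $K_{d+2,d+2}$ are circuits. Bulavka and Tancer [BT] disproved this for $d\ge5$. They left open the case $d=4$, and whether some other finite list of circuits works.

**Matrix completion.** Develin [De] described tropical rank-two matrices as configurations of points on a tree, with the matrices of Barvinok rank two forming a subcomplex. Bernstein [Be] used the tree picture to characterize $\mathcal B_{\mathbb Q}(2,2)$. In Develin's terms, he showed that the Barvinok subcomplex already detects every independent set.

Brakensiek, Dhar, Gao, Gopi and Larson [BDGGL] proved that $\mathcal B_{\mathbb F}(2,2)$ does not depend on $\mathbb F$, as was already known when $\min(a,b)\le1$. They conjectured an extension of Bernstein's theorem to all ranks, and showed that it would make every $\mathcal B_{\mathbb F}(a,b)$ independent of $\mathbb F$. They also record the question whether tensor products of generic Reed–Solomon codes are maximally recoverable.

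Brakensiek, Chen, Dhar and Zhang [BCDZ] gave a deterministic polynomial-time algorithm for these matroids, conditional on a conjecture of Mason. Tyomkyn [Ty] has since disproved that conjecture.

### New results

In Theorems 1 and 2, fix one of the following matroids, with rank function $\operatorname{rk}$:

- $\mathcal R_d$ with $d\ge4$, in which case $\mathbb F=\mathbb Q$;
- $\mathcal B_{\mathbb F}(a,b)$ with $a,b\ge2$ and $(a,b)\ne(2,2)$.

**Theorem 1 (universality).** From a symbolic matrix $M$ with $k$ rows one can construct, in polynomial time, a graph $G$ and non-edges $e_1,\dots,e_k$ such that for every set $I$ of rows,
$$\operatorname{rk}\big(G+\{e_i:i\in I\}\big)-\operatorname{rk}(G)=\operatorname{rank}_{\mathbb F(x)}M_I .$$
In the bipartite case the graph does not depend on $\mathbb F$.

In particular, the minors of the matroids $\mathcal R_4(K_n)$ are exactly the matroids representable over $\mathbb Q$.

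**Theorem 2 (complexity).** The following are equivalent under polynomial-time many-one reductions: deciding whether a graph is rigid (spanning), deciding whether a graph is independent, and Edmonds' problem over $\mathbb F$.

Kabanets and Impagliazzo [KI] proved that if singularity of symbolic matrices over $\mathbb Q$ is in NP, then either $\mathrm{NEXP}\not\subset\mathrm{P/poly}$ or the permanent has no polynomial-size arithmetic formulas. Any good characterization of rigidity in $\mathbb R^4$ would therefore prove this lower bound.

**Theorem 3 (no finite list of circuits).** Fix $d\ge4$ and $N$. For large $n$ there is a matroid on $E(K_n)$ that has the same circuits of size at most $N$ as $\mathcal R_d$, but in which some circuit of $\mathcal R_d$ is independent.

Thus no finite list of graphs describes $\mathcal R_d$ as the unique maximal matroid having those circuits. This settles both points left open above.

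**Theorem 4 (matrix completion and codes).**

1. Let $a,b\ge2$ and $(a,b)\ne(2,2)$. For every prime $q$, some graph with $O(\log q)$ vertices is independent in $\mathcal B_{\mathbb Q}(a,b)$ and dependent in $\mathcal B_{\mathbb F_q}(a,b)$.
2. For each $d\ge3$ there is a set $E$ of matrix positions with the following property. Every real filling of $E$ extends to a matrix of Kapranov rank at most $d$ over $\mathbb C$, but almost none extends to a matrix of Barvinok rank at most $d$.
3. Let $a,b\ge3$. For sufficiently large block lengths, the tensor product of a Reed–Solomon code with $a$ parity checks and an MDS code with $b$ parity checks is never maximally recoverable.

Part 1 disproves the conjecture of [BDGGL]. It covers every pair $(a,b)$ for which independence of the characteristic was not known.

The paper does not settle rigidity in dimension 3, or the complexity of $\mathcal B_{\mathbb F}(2,2)$.

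### Method

The construction has a parallel in Develin's view of a rank-two matrix. Such a matrix is a configuration of points on a line, it can be read by rows or by columns, and its row and column scalings are removed by fixing a base point. We work over a field, and plant a collinear configuration inside a generic configuration of higher rank.

The obstacle is that positions are generic, so every gadget acts with uncontrolled coefficients. We build gadgets whose coefficients are only row and column scalings. These cancel when entries are routed through base rows and a base column.

The gadgets use the ideas of Bolker and Roth [BR] on complete bipartite frameworks. The cancellation was suggested by the tilings of Fomin and Pylyavskyy [FP]. The arithmetic in §4 is in the style of von Staudt.

## 2. Strains and motions

Each vertex $v$ has a *position* $p_v$, which is a vector over a field $K\supset\mathbb F$. The coordinates of all positions are algebraically independent over $\mathbb F$. We treat two models together.

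**Model R.** Here $\mathbb F=\mathbb Q$ and $p_v\in K^5$. A *velocity* of $v$ is a linear form $f_v$ on $K^5$ with $f_v(p_v)=0$.

**Model B.** Vertices are *rows*, with positions in $K^a$, or *columns*, with positions in $K^b$. A velocity of a row is any linear form on $K^b$, and a velocity of a column is any linear form on $K^a$. Pairs always consist of a row and a column. By transposing, we assume $a\ge2$ and $b\ge3$.

The *strain* of a pair is
$$s(u,v)=f_u(p_v)+f_v(p_u).$$
This is a linear functional of the velocities. In model B, the matroid of these functionals is by definition $\mathcal B_{\mathbb F}(a,b)$.

In model R the matroid is $\mathcal R_4$. Indeed, write $p_v=c_v(1,P_v)$ and $f_v(1,y)=c_v\langle V_v,P_v-y\rangle$. Then $s(u,v)=c_uc_v\langle V_u-V_v,P_u-P_v\rangle$.

A *motion* of a graph is a choice of velocities with zero strain on every edge. It is *trivial* if all pairs have zero strain. A graph is *rigid* if all its motions are trivial. Let $\delta(v)$ be the dimension of the space of velocities of $v$. It equals 4 in model R, $b$ for a row, and $a$ for a column.

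We use the following standard facts.

**(F1)** Given the velocities of $\delta(v)$ other vertices $u$, exactly one velocity of $v$ gives prescribed values to the strains $s(u,v)$. This is interpolation of a linear form on a basis.

**(F2)** The graph $K_4$ in model R, or $K_{a,b}$ in model B, is independent and rigid. By (F1), both properties survive the addition of a vertex $v$ with $\delta(v)$ edges.

**(F3)** The number $\operatorname{rk}(G+D)-\operatorname{rk}(G)$ is the rank of the strains of the pairs in $D$, restricted to the motions of $G$.

**(F4)** Let an $m$-dimensional space of quadratic forms be defined in terms of certain positions. Evaluations at up to $m$ other positions are linearly independent on this space, because a nonzero form does not vanish at a generic point.

**(F5)** (Whiteley [Wh].) The cone over $G$ has $\mathcal R_{d+1}$-rank equal to $|V(G)|$ plus the $\mathcal R_d$-rank of $G$. In particular, coning preserves and reflects both independence and rigidity.

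By (F5), the constructions for $\mathcal R_d$ need only be made for $d=4$.

## 3. Gadgets

Let $U$ and $W$ be disjoint vertex sets, on opposite sides in model B. A *gadget for* $(U\mid W)$ is a graph on $U\cup W$ and some *new* vertices, each of whose edges has a new endpoint, with the following property. There are nonzero scalars $\lambda_u$ such that velocities on $U\cup W$ extend to a motion if and only if
$$\sum_{u\in U}\lambda_u\,s(u,w)=0\qquad\text{for every }w\in W.\tag{1}$$
We will not need the values of the $\lambda_u$. What matters is that they are the same for every $w$, and that no other condition is imposed. Different gadgets always receive different new vertices.

**Proposition 5.** In both models there are gadgets with $|U|=2$ and $1\le|W|\le3$. In model R there is also one with $|U|=|W|=3$. The graphs do not depend on $\mathbb F$.

**The basic graph.** Add new vertices to $U$, on the same side, to get a set $X$ with one more element than the dimension of its position space. There is a relation $\sum_{x\in X}\lambda_xp_x=0$, unique up to scale, and all $\lambda_x$ are nonzero.

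Let $Z$ be a set of new vertices on the side of $W$ whose positions form a basis, and put $Y=W\cup Z$. In model R, $|X|=6$ and $|Z|=5$. Let $\Gamma(U\mid W)$ be the complete bipartite graph between $X$ and $Y$, with the pairs $U\times W$ removed.

*Every motion of $\Gamma(U\mid W)$ satisfies (1).* For each $y\in Y$,
$$\sum_{x\in X}\lambda_x\,s(x,y)=\Big(\sum_{x\in X}\lambda_xf_x\Big)(p_y).$$
The left side vanishes for $y\in Z$, so $\sum\lambda_xf_x=0$. Taking $y\in W$ gives (1).

*Constructing motions.* Suppose numbers $t(u,w)$ satisfy $\sum_u\lambda_ut(u,w)=0$ for each $w$. Extend $t$ by zero to $X\times Y$. For each $y$ there is a linear form $\eta_y$ with $\eta_y(p_x)=t(x,y)$ for all $x\in X$. For any bilinear form $F$, put
$$f_x=F(p_x,\cdot),\qquad f_y=\eta_y-F(\cdot,p_y).\tag{2}$$
Then $s(x,y)=t(x,y)$ on all of $X\times Y$. In model B this is a motion. In model R it is a motion provided that
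$$F(p_x,p_x)=0\quad(x\in X),\qquad F(p_y,p_y)=\eta_y(p_y)\quad(y\in Y).\tag{3}$$

**Proof of Proposition 5.** Write $U^\perp$ for the space of linear forms vanishing on the positions of $U$.

*Case 1: $|U|=2$ and $|W|\le2$.* We show that $\Gamma(U\mid W)$ is a gadget. Given velocities satisfying (1), put $t(u,w)=s(u,w)$. Formula (2) reproduces these velocities if
$$F(p_u,\cdot)=f_u\quad(u\in U),\qquad F(\cdot,p_w)=\eta_w-f_w\quad(w\in W).$$
The two prescriptions agree at each $(p_u,p_w)$. The positions in $U$ are independent, as are those in $W$, so such an $F$ exists. This finishes model B.

In model R, (3) already holds on $U\cup W$, and nine new vertices remain. We may add to $F$ any element of $U^\perp\otimes W^\perp$. In suitable coordinates, $U^\perp=\langle z_3,z_4,z_5\rangle$ and $W^\perp\supseteq\langle z_1,z_2,z_5\rangle$. The nine products are distinct monomials. By (F4), we can satisfy (3) at the nine new vertices.

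*Case 2: $|U|=2$ and $|W|=3$.* Take a new copy $w'$ of each $w$, forming a set $W'$. Attach the Case 1 gadgets $(\{w,w'\}\mid U)$. They impose
$$s(u,w')=\alpha_w\,s(u,w)\quad(u\in U),$$
with $\alpha_w\ne0$. Attach also $\Gamma(U\mid W')$. Condition (1) is then necessary.

Conversely, assume (1). Apply (2) to $\Gamma(U\mid W')$ with $t(u,w')=\alpha_ws(u,w)$, choosing $F$ with $F(p_u,\cdot)=f_u$ for $u\in U$.

In model R we may add to $F$ any element of $U^\perp\otimes(K^5)^*$. These elements give a space of quadratic forms of dimension $15-3=12$. There are $4+8=12$ vertices of $\Gamma(U\mid W')$ outside $U$, so (F4) lets us satisfy (3). In both models, the motion then extends over the Case 1 gadgets.

*Case 3: model R and $|U|=|W|=3$.* Take new copies $U'$ and $W'$. Attach the Case 2 gadgets $(\{u,u'\}\mid W)$ and $(\{w,w'\}\mid U')$. They impose
$$s(u',w)=\alpha_u\,s(u,w),\qquad s(u',w')=\beta_w\,s(u',w).$$
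Attach also $\Gamma(U'\mid W')$. Then (1) is necessary, with coefficients $\lambda_{u'}\alpha_u$.

Conversely, apply (2) to $\Gamma(U'\mid W')$ with $t(u',w')=\alpha_u\beta_ws(u,w)$. We need (3) at its 14 vertices $v$, together with the nine conditions
$$F(p_{u'},p_w)=\alpha_us(u,w)-f_w(p_{u'}).$$
It suffices to show that the 23 tensors $p_v\otimes p_v$ and $p_{u'}\otimes p_w$ are independent.

The spans of the positions of $U'$ and of $W$ meet in a line $Ko$. In any linear relation among the 23 tensors, the part involving the $p_{u'}\otimes p_w$ is symmetric. It is therefore a multiple of $o\otimes o$.

The vector $o$ is proportional to no $p_{u'}$, so $o\otimes o$ and the three tensors $p_{u'}\otimes p_{u'}$ are independent. The quadratic forms vanishing at these four points form an 11-dimensional space. Apply (F4) to the other 11 vertices. It follows that $o\otimes o$ and the 14 tensors $p_v\otimes p_v$ are independent. The nine tensors $p_{u'}\otimes p_w$ are also independent, so the relation is zero. ∎

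## 4. Computing with points on a line

The *colours* are the points $\infty,0,1,x_1,\dots,x_n$ of a projective line. Represent them by $\pi_\infty=(0,1)$ and $\pi_c=(1,c)$ for $c\ne\infty$.

A *network* has unknowns $t_e$, each with a colour $c(e)$, and two kinds of equations:

- a *zero equation* $t_e=0$;
- a *node* $(y,y',y'')_x$, which is the equation $y=y'+xy''$. Here $x\in\{1,x_1,\dots,x_n\}$, and the unknowns $y,y',y''$ have colours $x,0,\infty$.

Every unknown must occur in one, two or three nodes.

A node is a rank-two condition: it says that its three points $(\pi_{c(e)},t_e)$ are collinear. Equivalently, $t_e=\varphi(\pi_{c(e)})$ for its three unknowns and some linear form $\varphi$ on $K^2$, which is then unique.

**Lemma 6.** From a $k\times l$ symbolic matrix $M$ one can construct in polynomial time a network, independent of $\mathbb F$, with the following properties.

- It has $l$ more unknowns than equations.
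- Its solutions are parametrized linearly and bijectively by $\xi\in K^l$.
- It has $k$ distinct *output* unknowns, occurring in no zero equation, whose values are the entries of $M\xi$.

**Proof.** Call an unknown of colour $\infty$ a *signal*. Start with signals $\xi_1,\dots,\xi_l$. Below, $y$ and $y'$ are new unknowns, and each entry $0$ is a new unknown with its own zero equation.

The nodes
$$(0,y,\beta)_x,\qquad(0,y,\alpha)_1$$
define a new signal $\alpha=x\beta$. For $x=1$ they copy $\beta$. The nodes
$$(y,0,\alpha)_1,\qquad(0,y',\beta)_1,\qquad(y,y',\gamma)_1$$
impose $\gamma=\alpha+\beta$. They add if $\gamma$ is the new signal, and subtract if $\alpha$ is.

Each of these gates has as many new unknowns as equations, and determines its new unknowns uniquely. Compute $M\xi$ with these gates, forming integer multiples by repeated doubling. Insert copies so that each input is used, each signal is used at most twice after its creation, and the outputs are distinct. ∎

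## 5. Proof of Theorem 1

We turn the network of Lemma 6 into a graph $G$.

**The ground.** Take a vertex $r_c$ for each colour, a base vertex $h$, and a set $J$.

- In model R, $|J|=3$.
- In model B, the $r_c$ are rows, $h$ is a column, and $J$ consists of $a-2$ rows. Take also a row $j_0$ and a set $H$ of $b-3$ columns.

Add further *anchor* vertices: four in model R, or $a$ rows and $b$ columns in model B. All these vertices form the *ground*. By (F2), we can put an independent rigid graph on them.

Modulo the span of the positions of $J$, the positions $p_{r_c}$ are generic vectors in a plane. Choose coordinates in this plane so that
$$p_{r_c}\equiv\kappa_c\pi_c,\qquad\kappa_c\ne0.$$
This realizes $x_1,\dots,x_n$ as cross-ratios in $K$. They are algebraically independent over $\mathbb F$, so we may identify them with the variables of $M$.

**Further vertices.**

- For each node $\nu$, add a set $L_\nu$ of vertices joined to all of $J$. It consists of two vertices in model R, or one column in model B.
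- For each unknown $e$, add a vertex $m_e$ joined to all of $J$. In model B it is a column and is also joined to $j_0$.
- For each occurrence of an unknown $e$ in a node $\nu$, add a vertex $A_{\nu e}$. In model B it is a row joined to all of $H$.

For each zero equation $t_e=0$, add the edge $r_{c(e)}m_e$.

**Gadgets.** For each occurrence, each unknown and each node respectively, attach a gadget for
$$(\{r_{c(e)},A_{\nu e}\}\mid L_\nu\cup\{m_e\}),\qquad(\{h,m_e\}\mid\{A_{\nu e}\}_{\nu\ni e}),\qquad(\{h\}\cup L_\nu\mid\{A_{\nu e}\}_{e\in\nu}).$$
Proposition 5 provides all of these. For certain nonzero scalars $\rho_{\nu e},\mu_e,\sigma_\ell$, they impose exactly the following conditions at each $A=A_{\nu e}$:
$$s(A,j)=\rho_{\nu e}\,s(r_{c(e)},j)\qquad(j\in L_\nu\cup\{m_e\}),\tag{4}$$
$$s(A,h)=\mu_e\,s(A,m_e),\tag{5}$$
$$s(A,h)=\sum_{\ell\in L_\nu}\sigma_\ell\,s(A,\ell).\tag{6}$$

**The motions of $G$.** The ground is rigid. After subtracting a trivial motion, we may therefore assume that all ground velocities are zero.

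The edges from $m_e$ to $J$, and to $j_0$ in model B, confine $f_{m_e}$ to a one-dimensional space. A coordinate on that space is
$$t_e:=\mu_e\,s(r_{c(e)},m_e)/\kappa_{c(e)}.$$
The edge $r_{c(e)}m_e$, when present, says that $t_e=0$.

For $\ell\in L_\nu$, the form $f_\ell$ vanishes on $J$, so it is a form on the quotient plane. Put
$$\varphi_\nu=\sum_{\ell\in L_\nu}\sigma_\ell f_\ell .$$
In model B there is one summand, and it is arbitrary. In model R the two summands range over two distinct lines in the dual plane. In both cases $\varphi_\nu$ is an arbitrary form on the plane, and it determines the $f_\ell$.

The equations (4) and (5), together with the edges to $H$ in model B, prescribe exactly $\delta(A)$ strains at $A$. By (F1), they determine $f_A$ and impose nothing else. Substituting them in (6) gives
$$\rho_{\nu e}\,\kappa_{c(e)}\,t_e=\rho_{\nu e}\,\kappa_{c(e)}\,\varphi_\nu(\pi_{c(e)}).$$
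The uncontrolled scalars cancel, leaving $t_e=\varphi_\nu(\pi_{c(e)})$. For the three unknowns of $\nu$, these conditions are exactly the node equation.

So the motions that vanish on the ground, restricted to the vertices that are not new vertices of gadgets, correspond bijectively to the solutions of the network.

Let $e_1,\dots,e_k$ be the pairs $r_{c(e)}m_e$ belonging to the outputs. Their strains are nonzero multiples of the entries of $M\xi$. Theorem 1 follows from (F3) and (F5). ∎

The construction fails in the two excluded cases. In dimension 3, Case 1 would offer four quadratic forms for seven conditions. In $\mathcal B_{\mathbb F}(2,2)$, the vertex $A_{\nu e}$ would have two degrees of freedom for three strains.

## 6. Proof of Theorem 2

**Reduction to Edmonds' problem.** Independence and rigidity each assert that an $m\times m'$ symbolic matrix $B$, the rigidity matrix, has rank at least a given $r$. We may assume $r\le\min(m,m')$. The assertion is equivalent to nonsingularity of
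$$\begin{pmatrix}B&P\\Q&0\end{pmatrix},$$
where $P$ and $Q$ are matrices of new variables, of sizes $m\times(m-r)$ and $(m'-r)\times m'$.

**Reduction from Edmonds' problem.** We first remove all slack from the gadgets. For a gadget $(U\mid W)$ of §5, let $S$ be the space of its motions that vanish on $U\cup W$, extended by zero to the anchors.

If $S\ne0$, then by (F1) some element of $S$ has nonzero strain between a new vertex and an anchor. Add that edge. This lowers $\dim S$ by one. It does not change which velocities extend, since the new strain can be corrected by an element of $S$.

Repeat until $S=0$, and then delete redundant edges of the gadget. Extensions are now unique and the edges are independent. The $|W|$ equations (1) are independent by (F1). Hence the gadget has exactly
$$|W|+\sum_{v\text{ new}}\delta(v)$$
edges. There are finitely many types of gadget, so these choices can be fixed in advance.

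Now let $M$ be an $l\times l$ symbolic matrix. Build $G$ with the modified gadgets, and put $G'=G+\{e_1,\dots,e_l\}$. The motions of $G'$ that vanish on the ground form a space isomorphic to $\ker M$. So $G'$ is rigid if and only if $M$ is nonsingular.

Count the edges of $G'$ outside the ground graph, and subtract $\sum\delta(v)$ over the vertices outside the ground. The contributions are:

- $-2$ for each set $L_\nu$;
- $-1$ for each vertex $m_e$;
- $+1$ for each vertex $A_{\nu e}$ together with its equations (4)–(6), hence $+3$ per node;
- $+1$ for each zero equation and each output.

The total is the number of network equations, minus the number of unknowns, plus $l$. This is zero by Lemma 6. Thus $G'$ has as many edges as a basis, and it is independent if and only if it is rigid. For $d>4$, apply (F5). ∎

## 7. Proof of Theorem 3

We construct arbitrarily large circuits that are closed sets, and then relax them. Tyomkyn [Ty] used relaxation in this way for bipartite rigidity. We begin in model R.

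**Tiles.** Call $\Gamma(U\mid W)$ with $|U|=|W|=2$ a *tile*, and call $U\cup W$ its *terminals*. A tile is $K_{6,7}$ minus a 4-cycle, so it has 38 edges and nine new vertices.

Extensions over a tile are unique. To see this, take a motion that vanishes on the terminals. It has zero strain on all of $X\times Y$. Since $\sum\lambda_xf_x=0$, it has the form (2) with $\eta=0$ and $F\in U^\perp\otimes W^\perp$. The nine conditions (3) at the new vertices are independent on this nine-dimensional space, so $F=0$.

The linear combinations of a tile's edge equations that eliminate the new velocities therefore form a space of dimension $38-36=2$. This space maps isomorphically onto the span of the two equations (1).

**The graph.** For $m\ge4$, take vertices $g,h$ and $A_i,\ell_i$ for $i\in\mathbb Z/m$. Let $G_m$ be the union of the $2m$ tiles
$$\Gamma(\{g,A_i\}\mid\{\ell_i,\ell_{i+1}\}),\qquad\Gamma(\{h,\ell_i\}\mid\{A_{i-1},A_i\}).$$

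Let $\Omega$ be the graph of omitted pairs. It consists of the cycle $\ell_1A_1\ell_2A_2\cdots$, the pairs $g\ell_i$, and the pairs $hA_i$. Every vertex of $\Omega$ other than $g$ and $h$ has degree 3. By (F1), $\Omega$ is independent, and remains so after adding any one pair.

The tiles impose the $4m$ equations
$$s(A_i,\ell_j)=\rho_i\,s(g,\ell_j),\qquad s(A_i,\ell_j)=\mu_j\,s(A_i,h)\qquad(j=i,i+1).$$
These link the $4m$ strains of $\Omega$ in a single cycle. They have the nowhere-zero solution
$$s(g,\ell_j)=\mu_j,\qquad s(A_i,h)=\rho_i,\qquad s(A_i,\ell_j)=\rho_i\mu_j.\tag{7}$$
So they satisfy exactly one linear dependence up to scale, and it involves all of them. Hence $G_m$ contains exactly one circuit, and this circuit meets all $2m$ tiles.

**$G_m$ is closed.** We show that every non-edge has nonzero strain in some motion.

For a pair of vertices of $\Omega$, prescribe the strains (7). If the pair is not an edge of $\Omega$, prescribe strain 1 on it as well. Then extend over the tiles.

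For the remaining pairs we use motions of $\Omega$, all of which extend over the tiles. Fix a tile $T$. Order the vertices of $\Omega$ starting with the terminals of $T$, followed by the remaining one of $g,h$. Each non-terminal has at most three earlier neighbours. By (F1):

- every motion of the omitted 4-cycle of $T$ extends to $\Omega$;
- for each vertex $v$ of $\Omega$ outside $T$, some motion of $\Omega$ vanishes on the terminals of $T$ and has $f_v\ne0$. It can be defined over the field generated by the positions of $\Omega$.

Let $x$ be a new vertex of $T$ and let $xv$ be a non-edge. There are three cases.

*The vertex $v$ lies in $T$.* Then $x$ and $v$ lie on the same side of $K_{6,7}$. The two terminals on that side are strained by a motion of the 4-cycle, hence by a motion of $K_{6,7}$. By symmetry, some motion of $K_{6,7}$ strains $xv$. This motion extends to $\Omega$ and then over the other tiles.

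*The vertex $v$ lies in $\Omega$ but not in $T$.* Use the second motion above. Uniqueness gives $f_x=0$, and the nonzero form $f_v$ does not involve $p_x$. So $s(x,v)=f_v(p_x)\ne0$.

*The vertex $v$ is new in another tile $T'$.* Use the second motion for a terminal of $T'$ outside $T$. It induces a nonzero motion of the $K_{6,7}$ of $T'$. By (F1), this motion cannot vanish on four vertices of one side. So some new vertex $v'$ on the side of $v$ has $f_{v'}\ne0$. This form does not involve $p_x$, so $s(x,v')\ne0$. Exchanging $v$ and $v'$ is an automorphism of $G_m$, so $xv$ is also outside the closure.

**Relaxation.** By (F5), the iterated cone over $G_m$ is closed in $\mathcal R_d$ and contains exactly one circuit $C$. Moreover, $C$ contains the original circuit, so $|C|\ge2m$. The circuit $C$ is itself closed, since another element of its closure would create a second circuit. It stays closed when isolated vertices are added.

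Take $2m>N$ and truncate $\mathcal R_d(K_n)$ to rank $|C|$. Then $C$ is a circuit-hyperplane, so declaring it a basis gives a matroid [Ox]. Neither operation changes the circuits of size at most $N$. ∎

## 8. Proof of Theorem 4

**Part 1.** Apply Theorem 1 to the $1\times1$ matrix $(q)$. The graph has $O(\log q)$ vertices. The pair $e_1$ lies in the closure of $G$ in characteristic $q$, but not in characteristic 0. So the two matroids differ on this vertex set.

Every set independent in characteristic $q$ is independent in characteristic 0, since a minor that is nonzero modulo $q$ is nonzero. Hence some set is independent only in characteristic 0.

**Part 2.** Let $E$ be independent in $\mathcal B_{\mathbb Q}(d,d)$ and dependent in $\mathcal B_{\mathbb F_2}(d,d)$.

The complex matrices of rank at most $d$ project dominantly to $\mathbb C^E$. Tropicalization commutes with monomial maps [MS, Corollary 3.2.13], so their tropical variety projects onto $\mathbb R^E$. Its points are the matrices of Kapranov rank at most $d$ [DSS]. This proves the first assertion.

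A matrix of Barvinok rank at most $d$ has entries $\min_{k\le d}(\alpha_{ik}+\beta_{kj})$. This parametrization is continuous and piecewise linear. Suppose its image in $\mathbb R^E$ has positive measure. Then there is an open cone of parameters on which each minimum has a unique, constant minimizer $k(i,j)$, and for which the linear forms
$$y_{i,k(i,j)}+z_{k(i,j),j}\qquad(ij\in E)\tag{8}$$
are independent. For each $k$, the edges with minimizer $k$ therefore form a forest. So the forms (8) are independent in characteristic 2 as well.

Choose an integer point $(\alpha,\beta)$ in this cone. Over $\mathbb F_2(\tau)$, take the positions $p_i=(\tau^{\alpha_{ik}})_k$ and $p_j=(\tau^{\beta_{kj}})_k$. Write the velocities as $f_i=(\tau^{\alpha_{ik}}y_{ik})_k$ and $f_j=(\tau^{\beta_{kj}}z_{kj})_k$. Then
$$s(i,j)=\sum_k\tau^{\alpha_{ik}+\beta_{kj}}(y_{ik}+z_{kj}).$$
The lowest-order terms are the forms (8). So $E$ is independent at these positions, and hence at generic positions in characteristic 2. This is a contradiction.

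**Part 3.** Use the columns of the two parity-check matrices as positions. A codeword of the tensor code is exactly a linear dependence among strains. So the code is maximally recoverable exactly when its strain matroid is the generic one.

Both codes are MDS, so the positions on each side are in general linear position. Up to scaling, the Reed–Solomon positions are $(1,\theta,\dots,\theta^{a-1})$.

Take a network with one input $\beta$ that computes $\alpha=x_1\beta$ and $\alpha'=x_1\beta$ by separate multiplication gates, and outputs $\alpha-\alpha'$. Build its graph $G$ as in §5, with one change. Add a second set $J'$ of $a-2$ ground rows, and join the columns in $L_\nu$ for both nodes of the second gate to $J'$ instead of $J$.

Let $x_1'$ be the cross-ratio of $r_\infty,r_0,r_1,r_{x_1}$ modulo $J'$, normalized as before. The second gate now imposes $\alpha'=x_1'\beta$. The change in the factors $\kappa_c$ cancels, because $\alpha'$ and $\beta$ have the same colour. The output strain is thus a nonzero multiple of $(x_1-x_1')\beta$.

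For generic positions, $x_1'\ne x_1$. Indeed, $x_1$ does not involve the nonempty set $J'$. On the other hand, $x_1'$ is nonzero but vanishes when a point of $J'$ is placed on the line through $r_0$ and $r_{x_1}$. So the output pair is outside the generic closure of $G$.

Now use the positions of the code. A form vanishing on $J$ is a polynomial $\prod_{j\in J}(\theta-\theta_j)$ times a polynomial of degree at most one. So $x_1$ is the cross-ratio of the four parameters $\theta$. The same holds for $x_1'$, and hence $x_1=x_1'$.

The rigidity of the ground, the necessity of (1) with nonzero coefficients, and the derivation of the node equations use only general linear position. So every motion of $G$ has zero output strain, and the output pair lies in the closure of $G$. The matroid of the code is therefore not generic once the block lengths are large enough to contain $G$. ∎

## References

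[Be] D. I. Bernstein, Completion of tree metrics and rank 2 matrices, *Linear Algebra Appl.* 533 (2017), 1–13.

[BR] E. D. Bolker and B. Roth, When is a bipartite graph a rigid framework?, *Pacific J. Math.* 90 (1980).

[BCDZ] J. Brakensiek, Y. Chen, M. Dhar and Z. Zhang, From random to explicit via subspace designs with applications to local properties and matroids, arXiv:2510.13777.

[BDGGL] J. Brakensiek, M. Dhar, J. Gao, S. Gopi and M. Larson, Rigidity matroids and linear algebraic matroids with applications to matrix completion and tensor codes, *Combinatorica* 46 (2026); arXiv:2405.00778.

[BT] D. Bulavka and M. Tancer, Maximal matroids and counterexamples, arXiv:2606.14663.

[CJT] K. Clinch, B. Jackson and S. Tanigawa, Abstract 3-rigidity and bivariate $C_2^1$-splines II: Combinatorial characterization, *Discrete Analysis* (2022).

[De] M. Develin, The moduli space of $n$ tropically collinear points in $\mathbb R^d$, *Collect. Math.* 56 (2005).

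[DSS] M. Develin, F. Santos and B. Sturmfels, On the rank of a tropical matrix, in *Combinatorial and Computational Geometry*, MSRI Publ. 52, 2005.

[FP] S. Fomin and P. Pylyavskyy, Incidences and tilings, arXiv:2305.07728.

[JJV] B. Jackson, T. Jordán and S. Villányi, Rank contributions of vertices in rigidity matroids of clique covered graphs, arXiv:2607.26266.

[JT] B. Jackson and S. Tanigawa, Maximal matroids in weak order posets, *J. Combin. Theory Ser. B* 165 (2024), 20–46.

[KI] V. Kabanets and R. Impagliazzo, Derandomizing polynomial identity tests means proving circuit lower bounds, *Comput. Complexity* 13 (2004).

[KNN] G. Kalai, E. Nevo and I. Novik, Bipartite rigidity, *Trans. Amer. Math. Soc.* 368 (2016).

[La] G. Laman, On graphs and rigidity of plane skeletal structures, *J. Engrg. Math.* 4 (1970).

[MS] D. Maclagan and B. Sturmfels, *Introduction to Tropical Geometry*, AMS, 2015.

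[Ox] J. Oxley, *Matroid Theory*, 2nd ed., Oxford University Press, 2011.

[RW] O. E. Raz and A. Wigderson, Subspace arrangements, graph rigidity and derandomization through submodular optimization, arXiv:1901.09423.

[Ty] M. Tyomkyn, Generic tensor products are not maximal, arXiv:2610.37616.

[Wh] W. Whiteley, Cones, infinity and one-story buildings, *Structural Topology* 8 (1983).
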